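# Large sets without measures: Rogers's problem and the increasing sets lemma for arbitrary gauges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frostman's lemma certifies that a set is large by constructing a measure on it. For general gauge functions in general metric spaces, such a measure need not exist. We show that the other main structure theorems for Hausdorff measures nevertheless hold for every continuous gauge. The increasing sets lemma holds in every metric space. Every analytic set of positive measure contains a compact set of positive measure. Every analytic set of non-σ-finite measure contains continuum many disjoint compact sets of non-σ-finite measure; this answers a problem of C. A. Rogers recorded by Davies in 1968. As a consequence, choosing a point in a closed set of positive Hausdorff measure is, relative to an oracle, at least as hard as weak König's lemma exactly when the measure is not σ-finite.

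## 1. Introduction

A *gauge* is a continuous nondecreasing function $h:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. Put $h(\infty)=\sup h$. The gauge is *doubling* if $h(2t)/h(t)$ is bounded near $0$. In a metric space $(X,d)$, write $|C|$ for the diameter of $C$, and for $0<\delta\le\infty$ let

$$
\mathcal H^h_\delta(E)=\inf\Big\{\sum_i h(|C_i|):E\subseteq\bigcup_iC_i,\ |C_i|\le\delta\Big\},\qquad \mathcal H^h=\sup_{\delta>0}\mathcal H^h_\delta .
$$

A set is *σ-finite* (for $h$) if it is a countable union of sets of finite $\mathcal H^h$-measure. It is *analytic* if it is empty or a continuous image of $\mathbb N^{\mathbb N}$. Borel subsets of complete separable metric spaces are analytic. We write $g=o(h)$ if $g(t)/h(t)\to0$ as $t\to0$.

### Previous results

Pauly and Fouché [PF] determined how hard it is to construct a Frostman measure on a closed subset of $[0,1]$. Their analysis uses two witnesses of largeness. One is the measure itself, obtained from max-flow/min-cut. The other is Shmerkin's continuous map with all fibres large, which shows that finding a point in a large closed set is as hard as finding one in an arbitrary nonempty closed set. Kjos-Hanssen and Reimann [KR] and Gruner and Reimann [GR] studied a third witness, the large compact subset, in Cantor space.

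Which of these witnesses exist for a general space and gauge? This is the subject of two old problems.

**Rogers's problem.** Davies [D68] records the following questions of Rogers, which had then "remained unsolved for some years". Let $\Omega$ be a compact metric space that is not σ-finite for a continuous gauge $h$.

> I. Does $\Omega$ have a subset of finite positive $\mathcal H^h$-measure?
>
> II. Does $\Omega$ contain $2^{\aleph_0}$ disjoint closed sets, each of non-σ-finite $\mathcal H^h$-measure?

The answer to I is positive in Euclidean space (Besicovitch [B52], and Davies [D52] for analytic sets) and in finite-dimensional compact spaces (Larman [La]). The strongest result is Howroyd's [H95]. It covers analytic sets when the gauge is doubling, when the space has finite structural dimension, or when the space is ultrametric.

Davies [D68] showed how to deduce II from the existence of subsets of finite positive measure. He expected I to be false in general and II to be true. Davies and Rogers [DR] then refuted I, which closed that route to II. Their example remains under study [Go].

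**The increasing sets problem.** The *increasing sets lemma* says that $\mathcal H^h_\delta$ is continuous along increasing sequences of sets. It is the step that produces compact subsets of analytic sets. Davies [D70] proved it under additional hypotheses, which cover $h(t)=t^s$ in every metric space; see also [R70] and [Fr, §471]. Howroyd's thesis [H94] examines sufficient conditions and the problem of finding a counterexample for general gauges.

I know of no previous solution of Problem II, or of the increasing sets problem for general continuous gauges.

### New results

In Theorems A–D, $h$ is an arbitrary gauge.

**Theorem A.** *Let $E_1\subseteq E_2\subseteq\cdots$ be subsets of any metric space, and let $0<\delta\le\infty$. Then*
$$\mathcal H^h_\delta\Big(\bigcup_nE_n\Big)=\lim_n\mathcal H^h_\delta(E_n).$$

**Theorem B.** *For every analytic set $A$ in a metric space,*
$$\mathcal H^h(A)=\sup\{\mathcal H^h(K):K\subseteq A\text{ compact}\}.$$

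**Theorem C.** *Let $A$ be an analytic set that is not σ-finite for $h$. There are a compact $K\subseteq A$, a continuous map $\pi:K\to2^{\mathbb N}$, and a gauge $g=o(h)$ such that*
$$\mathcal H^g(\pi^{-1}(z))>0\qquad\text{for every }z\in2^{\mathbb N}.$$
*The fibres of $\pi$ are therefore $2^{\aleph_0}$ disjoint compact sets, none of them σ-finite for $h$. In particular, Problem II has a positive answer.*

The existence of $g$ also extends results of Besicovitch [B56] and Rogers [R62] to all analytic metric spaces. The proof gives an exact min–max formula, Corollary 8.

For a complete computable metric space $X$, let $\mathrm C_X$ be the problem of finding a point in a nonempty closed set, given an enumeration of basic balls whose union is its complement. Let $\mathrm{HC}^h_X$ be its restriction to closed sets of positive $\mathcal H^h$-measure. The problem $\mathrm C_{2^{\mathbb N}}$ is equivalent to weak König's lemma. We write $\le_{\mathrm W}$ for Weihrauch reducibility, as in [PF].

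**Theorem D.** *We have $\mathrm C_{2^{\mathbb N}}\le_{\mathrm W}\mathrm{HC}^h_X$ relative to some oracle if and only if $X$ is not σ-finite for $h$.*

Thus, up to an oracle, non-σ-finiteness is the exact cause of the hardness that Pauly and Fouché observed on $[0,1]$.

Section 7 shows that Problem I has a negative answer for *every* non-doubling gauge. It also determines how far continuity of $h$ can be relaxed.

### Conventions

We use the following standard facts [R70].

- Each $\mathcal H^h_\delta$ is an outer measure with the same null sets as $\mathcal H^h$.
- $\mathcal H^h$ is Borel regular, and hence continuous along increasing sequences of arbitrary sets.
- For any set $S$, the function $B\mapsto\mathcal H^h(S\cap B)$ is a Borel measure.
- If $g=o(h)$, every set that is σ-finite for $h$ is $\mathcal H^g$-null.

For $\delta<\infty$, a *sorted $\delta$-family* is a sequence $(C_i,r_i)_{i\ge1}$ with $C_i\ne\emptyset$, $|C_i|\le r_i$, and $\delta\ge r_1\ge r_2\ge\dots>0$. Its *cost* is $\sum_ih(r_i)$.

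If $X\neq\emptyset$ and $\mathcal H^h_\delta(E)<\gamma$, then $E$ is covered by a sorted $\delta$-family of cost less than $\gamma$. To obtain one, pad a cover with singletons, give the sets of diameter zero very small positive $r_i$, and reorder.

## 2. A compactness theorem for covers

Passing to a limit of covers is the classical approach to the increasing sets lemma [D70, R70]. The difficulty is that, in a noncompact space, covering sets may move without converging. For a doubling gauge one can afford to discard fixed dilates of their limiting positions. In general those dilates have infinite total cost. The main new point is Step 3 below, which deals with the points lying in infinitely many dilates.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. "For almost all $n$" means for all $n$ in some member of $\mathcal U$.

**Proposition 1.** *Let $\delta,\gamma<\infty$. For each $n$, let $(C_{n,i},r_{n,i})_i$ be a sorted $\delta$-family of cost at most $\gamma$ in a metric space $X$. Let $L$ be the set of points that belong to $\bigcup_iC_{n,i}$ for all sufficiently large $n$, and put $r_i=\lim_{n\to\mathcal U}r_{n,i}$. Then there are sets $D_i$ with $|D_i|\le r_i$ and*
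$$\sum_ih(r_i)+\mathcal H^h\Big(L\setminus\bigcup_iD_i\Big)\le\gamma .$$

*Proof.* We omit the superscript $h$. By continuity, $\sum_ih(r_i)\le\gamma$, so $r_i\downarrow0$. Put

$$\tau_N=\sum_{i>N}h(r_i),\qquad b=\gamma-\tau_0,\qquad f_i(x)=\lim_{n\to\mathcal U}\operatorname{dist}(x,C_{n,i})\in[0,\infty].$$

Since $d(x,y)\le f_i(x)+r_i+f_i(y)$, we have

$$|\{f_i\le t\}|\le r_i+2t. \tag{1}$$

Let $D_i=\{f_i=0\}$. Choose $\beta_i>0$ with $\sum_ih(r_i+2\beta_i)<\infty$, and set

$$R_m=\Big\{x:\ x\in\bigcup_iC_{n,i}\text{ for all }n\ge m,\text{ and }f_i(x)\ge\beta_i/m\text{ for all }i\Big\}.$$

The sets $R_m$ increase. A point of $L\setminus\bigcup_iD_i$ that lies in no $R_m$ belongs to infinitely many of the sets $\{f_i\le\beta_i\}$. By (1), such points form a null set. It therefore suffices to fix $m$ and show that $R=R_m$ satisfies $\mathcal H(R)\le b$.

Put $\theta_N=\min_{i\le N}\beta_i/m>0$. Thus

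$$f_i\ge\theta_N\ \text{ on }R\qquad(i\le N).\tag{2}$$

Choose points $c_{n,i}\in C_{n,i}$. Suppose $x\in R$ and $r_N<\varepsilon$. For almost all $n$, the point $x$ misses $C_{n,1},\dots,C_{n,N}$, and $r_{n,N}<\varepsilon$. Hence $x$ is within $\varepsilon$ of some $c_{n,i}$. This shows that $R$ is separable.

Call a set *$\rho$-bounded* if it is a finite union of sets of diameter at most $\rho$. We will repeatedly use the following observation.

> **(∗)** If $T$ is $\rho$-bounded and $f_i>\rho$ on $T$, then $T\cap C_{n,i}=\emptyset$ for almost all $n$.

Indeed, pick a point in each nonempty piece of $T$. For almost all $n$, each of these finitely many points has distance greater than $\rho$ from $C_{n,i}$.

**Step 1. If $S\subseteq R$ and $\mathcal H(S)<\infty$, then $\mathcal H(S)\le b$.**

Fix $\rho>0$ and $N$ with $r_N<\rho$. By separability, $S$ is an increasing union of relatively open, $(\theta_N/2)$-bounded sets $T_l$. By (2) and (∗), for each $l$ and almost all $n$, the sets $C_{n,i}$ with $i>N$ cover $T_l$ and have diameter less than $\rho$. Hence

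$$\mathcal H_\rho(T_l)\le\lim_{n\to\mathcal U}\Big(\gamma-\sum_{i\le N}h(r_{n,i})\Big)=b+\tau_N.$$

Since $\mathcal H(S)<\infty$, we have $\mathcal H(S\setminus T_l)\to0$. Thus $\mathcal H_\rho(S)\le b+\tau_N$. Let $N\to\infty$ and then $\rho\to0$.

By Step 1 and the continuity of $\mathcal H$ along increasing sequences, it remains to prove that $R$ is σ-finite. Put

$$B_i=R\cap\{f_i\le2r_i\}.$$

By (1), $|B_i|\le5r_i$.

**Step 2. The points of $R$ lying in only finitely many $B_i$ form a σ-finite set.**

By separability, it suffices to treat a set $T\subseteq R\setminus\bigcup_{i>N}B_i$ with $|T|\le\rho_0:=\theta_N/2$. We claim that

$$T'\subseteq T\text{ is }\rho\text{-bounded},\quad 0<\rho\le\rho_0\qquad\Longrightarrow\qquad\mathcal H_{\rho/2}(T')\le\gamma.\tag{3}$$

Let $M$ be the first index with $r_M<\rho/2$. For each $i<M$ we have $f_i>\rho$ on $T$. For $i\le N$ this follows from (2), and for $i>N$ it follows from $f_i>2r_i\ge\rho$. By (∗), for almost all $n$ the sets $C_{n,i}$ with $i\ge M$ cover $T'$ and have diameter less than $\rho/2$. This proves (3).

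Given $\varepsilon>0$, construct $T=T_0\supseteq T_1\supseteq\cdots$ so that $T_k$ is $2^{-k}\rho_0$-bounded and

$$\mathcal H_{\rho_0}(T_k\setminus T_{k+1})\le\varepsilon2^{-k-1}.$$

To obtain $T_{k+1}$, take a $2^{-k-1}\rho_0$-cover of $T_k$ of finite cost, which exists by (3). Then intersect $T_k$ with the union of a sufficiently large finite part of this cover.

The set $T_\infty=\bigcap_kT_k$ satisfies $\mathcal H(T_\infty)\le\gamma$ by (3), and $\mathcal H_{\rho_0}(T\setminus T_\infty)\le\varepsilon$. Taking $\varepsilon=1,\frac12,\frac13,\dots$ covers $T$ by countably many sets of finite measure and a null set.

**Step 3. The set $Z$ of points lying in infinitely many $B_i$ has finite measure.**

Define a finitely additive measure on all subsets of $X$ by

$$\lambda(S)=\lim_{n\to\mathcal U}\ \sum_{i:\,c_{n,i}\in S}h(r_{n,i}).$$

Its total mass is at most $\gamma$. We will cover different parts of $Z$ using different values of $n$, and use $\lambda$ to bound the combined cost.

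Fix $\rho>0$. Choose $N_1<N_2<\cdots$ with

$$r_{N_1}<\rho,\qquad\sum_k\tau_{N_k}\le1,\qquad5r_{N_{k+1}}<\theta_{N_k}/2.$$

Let $V_k=\bigcup\{B_i:N_{k+1}<i\le N_{k+2}\}$ and $u_k=\operatorname{dist}(\cdot,V_k)$, with $u_k=\infty$ if $V_k$ is empty. The sets $V_k$ cover $Z$.

For finitely many distinct values of $t$, the sets $\{|u_k-t|\le\varepsilon\}$ are disjoint when $\varepsilon$ is small. So there are only countably many $t$ for which their $\lambda$-measure does not tend to zero with $\varepsilon$. Choose $t_k\in(0,\theta_{N_k}/4)$ with

$$\lim_{\varepsilon\to0}\lambda(\{|u_k-t_k|\le\varepsilon\})=0.\tag{4}$$

The sets

$$P_k=\{u_k\le t_k\}\setminus\bigcup_{j<k}\{u_j\le t_j\}$$

are disjoint and cover $Z$. The set $R\cap P_k$ is $(5r_{N_{k+1}}+2t_k)$-bounded, and $5r_{N_{k+1}}+2t_k<\theta_{N_k}$. By (2) and (∗), for almost all $n$ it is covered by the sets $C_{n,i}$ with $i>N_k$, and these have diameter less than $\rho$.

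Given $\varepsilon>0$, choose $M>N_k$ with $r_M<\varepsilon$. For almost all $n$, whenever $i>M$ and $C_{n,i}$ meets $P_k$, the point $c_{n,i}$ is within $\varepsilon$ of a point of $P_k$. It therefore belongs to

$$P_k\cup\bigcup_{j\le k}\{|u_j-t_j|\le\varepsilon\}.$$

Cover $R\cap P_k$ by these sets $C_{n,i}$ together with those having $N_k<i\le M$. Taking the limit along $\mathcal U$ gives

$$\mathcal H_\rho(R\cap P_k)\le\tau_{N_k}+\lambda(P_k)+\sum_{j\le k}\lambda(\{|u_j-t_j|\le\varepsilon\}).$$

Let $\varepsilon\to0$, using (4), and sum over $k$. This gives $\mathcal H_\rho(Z)\le1+\gamma$. Since $\rho$ was arbitrary, $\mathcal H(Z)\le1+\gamma$.

Steps 2 and 3 show that $R$ is σ-finite. ∎

**Proof of Theorem A.** Only "$\le$" needs proof, and we may assume the limit is finite. Let $\gamma$ be any larger real number.

If $\delta<\infty$, cover each $E_n$ by a sorted $\delta$-family of cost less than $\gamma$. Then $E=\bigcup_nE_n\subseteq L$, and Proposition 1 gives

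$$\mathcal H^h_\delta(E)\le\sum_ih(r_i)+\mathcal H^h\Big(L\setminus\bigcup_iD_i\Big)\le\gamma.$$

Now let $\delta=\infty$. If $h(\infty)\le\gamma$, cover $E$ by itself. Otherwise choose a finite $\delta'$ with $h(\delta')>\gamma$. Every cover of cost less than $\gamma$ is a $\delta'$-cover, so the finite case applies. ∎

## 3. Compact subsets

Say that a decreasing sequence of sets $A_n$ *shrinks to* a compact set $K$ if every open set containing $K$ contains some $A_n$. For example, a decreasing sequence of compact sets shrinks to its intersection.

**Lemma 2.** *Suppose $A_n$ shrinks to $K$, and the gauges $g_n$ converge pointwise to a gauge $g$. Then, for $0<\delta\le\infty$,*
$$\mathcal H^g_\delta(K)\ge\limsup_n\mathcal H^{g_n}_{2\delta}(A_n).$$

*Proof.* Take a $\delta$-cover of $K$ by subsets of $K$, with $g$-cost less than $c$. Enlarge its members to bounded open sets of diameter at most $2\delta$, keeping the cost below $c$, and pass to a finite subcover. For large $n$, this subcover covers $A_n$ and has $g_n$-cost less than $c$. ∎

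The next construction is the usual one from Choquet's capacitability theorem. Let $A=F(\mathbb N^{\mathbb N})$ with $F$ continuous. Given $m_1,m_2,\ldots\in\mathbb N$, put

$$A_n=F(\{\alpha:\alpha_k\le m_k\text{ for }k\le n\}),\qquad K=F(\{\alpha:\alpha_k\le m_k\text{ for all }k\}).\tag{5}$$

Here $A_0=A$. With $m_1,\dots,m_{n-1}$ fixed, $A_n$ increases to $A_{n-1}$ as $m_n\to\infty$.

**Lemma 3.** *In (5), $K$ is a compact subset of $A$, and $A_n$ shrinks to $K$.*

*Proof.* The set $K$ is a continuous image of a compact set. Suppose an open $U\supseteq K$ contains no $A_n$. Choose $\alpha^n$ with $\alpha^n_k\le m_k$ for $k\le n$ and $F(\alpha^n)\notin U$. A subsequence converges to some $\alpha$ with $\alpha_k\le m_k$ for all $k$. Then $F(\alpha)\in K\setminus U$, a contradiction. ∎

**Proof of Theorem B.** Let $0\le c<\mathcal H^h(A)$, and choose $\delta$ with $\mathcal H^h_{2\delta}(A)>c$. By Theorem A we can successively choose $m_n$ in (5) so that $\mathcal H^h_{2\delta}(A_n)>c$. Lemmas 2 and 3 give $\mathcal H^h(K)\ge c$. ∎

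## 4. Content modulo σ-finite sets

In Sections 4 and 5 we assume $d\le1$, so that $\mathcal H^h_\infty=\mathcal H^h_1$. Replacing $d$ by $\min(d,1)$ changes neither the topology nor any Hausdorff measure. Define the *reduced content*

$$\varphi^h(E)=\min\{\mathcal H^h_\infty(E\setminus S):S\text{ is σ-finite for }h\}.$$

The minimum is attained at the union of a minimizing sequence. The function $\varphi^h$ is monotone and subadditive, vanishes exactly on σ-finite sets, and satisfies $\varphi^h(E)\le h(|E|)$. Also,

$$\mathcal H^g_\infty\le\varphi^h\qquad\text{whenever }g\le h\text{ and }g=o(h).\tag{6}$$

For $0<\varepsilon<1$ and $\rho>0$, define the gauge

$$h_{\varepsilon,\rho}(t)=h(t)\max\{\varepsilon,\min(1,t/\rho)\}.$$

It equals $\varepsilon h$ on $[0,\varepsilon\rho]$, equals $h$ on $[\rho,\infty)$, and increases as $\rho$ decreases. Since $\varepsilon h\le h_{\varepsilon,\rho}\le h$, it has the same σ-finite sets as $h$.

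**Lemma 4.** *The following hold for arbitrary sets.*

*(a) If $E_n\uparrow E$, then $\varphi^h(E_n)\to\varphi^h(E)$.*

*(b) For fixed $\varepsilon$, we have $\varphi^{h_{\varepsilon,\rho}}(E)\to\varphi^h(E)$ as $\rho\to0$.*

*Proof.* (a) Let $S_n$ attain the minimum for $E_n$, and put $S=\bigcup_nS_n$. By Theorem A,

$$\varphi^h(E)\le\mathcal H^h_\infty(E\setminus S)=\lim_n\mathcal H^h_\infty(E_n\setminus S)\le\lim_n\varphi^h(E_n).$$

The reverse inequality follows from monotonicity.

(b) Suppose $\varphi^{h_{\varepsilon,1/n}}(E)<c$ for every $n$. It suffices to show $\varphi^h(E)\le c$. There is a single σ-finite set $S$ such that, for every $n$, the set $E\setminus S$ is covered by a sorted $1$-family with

$$\sum_ih_{\varepsilon,1/n}(r_{n,i})<c.$$

These families have $h$-cost at most $c/\varepsilon$. Proposition 1 gives sets $D_i$, with $|D_i|\le r_i$, that cover $E\setminus S$ up to a set of finite measure. If $r_i>0$, then $h_{\varepsilon,1/n}(r_{n,i})=h(r_{n,i})$ for almost all $n$. Taking limits of finite partial sums gives $\sum_ih(r_i)\le c$. Hence $\varphi^h(E)\le c$. ∎

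A *discount sequence* is a sequence of gauges of the form

$$g_0=h,\qquad g_n=(g_{n-1})_{1/2,\rho_n},\qquad0<\rho_n<1/n.$$

Its pointwise limit $g$ equals $g_n$ on $[1/n,\infty)$, and satisfies $g\le g_n=2^{-n}h$ near $0$. Thus $g$ is a gauge, $g\le h$, and $g=o(h)$.

**Proposition 5.** *If $A$ is analytic and $\varphi^h(A)>c>0$, then some compact $K\subseteq A$ has $\varphi^h(K)\ge c$.*

*Proof.* Build the sets (5) and a discount sequence together, keeping $\varphi^{g_n}(A_n)>c$. At stage $n$, first choose $m_n$ by Lemma 4(a), and then choose $\rho_n$ by Lemma 4(b), both applied to $g_{n-1}$. For the limit gauge $g$, Lemmas 2 and 3 give $\mathcal H^g_\infty(K)\ge c$. Now apply (6). ∎

## 5. Splitting and Rogers's problem

We show that a compact set splits into two parts, each retaining almost all of its reduced content. We first arrange that both parts retain a fixed amount of many test sets. A limiting argument then shows that they retain almost everything. This self-improvement is in the spirit of Vitushkin's instability of capacity.

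The first step is the familiar Borsuk–Ulam argument for simultaneous bisection, as in Hobby and Rice [HR].

**Lemma 6.** *Let $\psi_1,\dots,\psi_k$ be nonnegative, monotone, subadditive functions on the subsets of a nonempty finite set $V$. Suppose $\psi_j(\{v\})\le a$ for all $j$ and $v$. Then there is a partition $V=P_0\sqcup P_1$ with*
$$\psi_j(P_e)\ge\tfrac12\psi_j(V)-ka\qquad(j\le k,\ e=0,1).$$

*Proof.* Divide $[0,1]$ into equal intervals $J_v$, $v\in V$. Given $x=(x_0,\dots,x_k)$ in the unit sphere $S^k$, also cut $[0,1]$ into consecutive intervals of lengths $x_0^2,\dots,x_k^2$. Let $p_v(x)$ be the fraction of $J_v$ covered by the intervals with $x_i>0$.

Each $p_v$ is continuous and satisfies $p_v(-x)=1-p_v(x)$. For each $x$, at most $k$ of the numbers $p_v(x)$ lie strictly between $0$ and $1$, because there are at most $k$ cuts.

Let $Y_x$ be the random set containing each $v$ independently with probability $p_v(x)$. Put $G_j(x)=\mathbb E\,\psi_j(Y_x)$. Then $G_j$ is continuous and $G_j(-x)=\mathbb E\,\psi_j(V\setminus Y_x)$. By the Borsuk–Ulam theorem, some $x$ has $G_j(x)=G_j(-x)$ for all $j$. By subadditivity, both numbers are at least $\psi_j(V)/2$.

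Take $P_0=\{v:p_v(x)=1\}$ and $P_1=V\setminus P_0$. Almost surely, $Y_x\setminus P_0$ has at most $k$ elements and $V\setminus Y_x\subseteq P_1$. The inequalities follow. ∎

**Proposition 7.** *If $K$ is compact and $\varphi^h(K)>c>0$, there are disjoint compact sets $K_0,K_1\subseteq K$ with $\varphi^h(K_0)>c$ and $\varphi^h(K_1)>c$.*

*Proof.* Work inside $K$. Write $\varphi^h(K)=c+2\theta$, and choose $\varepsilon\in(0,1)$ with $\varepsilon(c+\theta)<\theta/8$.

Let $\mathcal B$ be a countable base of $K$ that contains $\emptyset$ and is closed under finite unions. List, allowing repetitions, all sets $W=K\setminus U$ with $U\in\mathcal B$ and $\varphi^h(W)>\theta$ as $W_1,W_2,\dots$. By Lemma 4(b), choose gauges $h_j=h_{\varepsilon,\rho_j}$ with $\varphi^{h_j}(W_j)>\theta$.

For each $n$, partition $K$ into finitely many σ-compact cells $Q$ with $h(|Q|)\le\theta/(4n)$. Successive differences of a fine finite open cover give such cells. Apply Lemma 6 to the set of cells and the functions

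$$\psi_j(P)=\varphi^{h_j}\Big(W_j\cap\bigcup P\Big),\qquad j\le n.$$

We obtain a partition $K=P_{n,0}\sqcup P_{n,1}$ into σ-compact sets with

$$\varphi^{h_j}(W_j\cap P_{n,e})\ge\theta/4\qquad(j\le n,\ e=0,1).\tag{7}$$

It suffices to find $n$ for which both parts have $\varphi^h>c$. Lemma 4(a) then supplies the compact subsets.

Suppose instead that, for every $n$, one part $P_n$ has $\varphi^h(P_n)\le c$. Cover $P_n$, up to a σ-finite set, by a sorted $1$-family $(C_{n,i},r_{n,i})_i$ of compact sets with cost less than $c+\theta/2$.

The nonempty compact subsets of $K$ form a compact space in the Hausdorff metric. Pass to a subsequence along which $C_{n,i}\to D_i$ and $r_{n,i}\to r_i$ for every $i$. Then $|D_i|\le r_i$ and $\sum_ih(r_i)\le c+\theta/2$.

Choose $N$ with $\sum_{i>N}h(r_i)<\theta/8$. For $i\le N$, choose $U_i\in\mathcal B$ containing $D_i$ so that $\sum_{i\le N}h(|U_i|)<c+\theta$. Subadditivity gives

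$$\varphi^h\Big(K\setminus\bigcup_{i\le N}U_i\Big)>\theta.$$

Thus $K\setminus\bigcup_{i\le N}U_i=W_j$ for some $j$.

Choose $M>N$ with $r_M<\varepsilon\rho_j$. For all sufficiently large $n\ge j$ in the subsequence,

$$C_{n,i}\subseteq U_i\ \ (i\le N),\qquad\sum_{N<i\le M}h(r_{n,i})<\theta/8,\qquad r_{n,M}<\varepsilon\rho_j.$$

For such $n$, the sets $C_{n,i}$ with $i>N$ cover $W_j\cap P_n$ up to a σ-finite set. Since $h_j\le h$ everywhere and $h_j=\varepsilon h$ on $[0,\varepsilon\rho_j]$,

$$\varphi^{h_j}(W_j\cap P_n)\le\sum_{N<i\le M}h(r_{n,i})+\varepsilon\sum_{i>M}h(r_{n,i})<\frac\theta8+\frac\theta8.$$

This contradicts (7). ∎

**Proof of Theorem C.** Fix any $c$ with $0<c<\varphi^h(A)$. Proposition 5, applied with a slightly larger constant, gives a compact $K_\emptyset\subseteq A$ with $\varphi^h(K_\emptyset)>c$.

We construct a discount sequence $(g_n)$ and compact sets $K_s$, indexed by binary strings, such that $\varphi^{g_n}(K_s)>c$ for all $s\in2^n$. Given stage $n$, apply Proposition 7 with the gauge $g_n$ to find disjoint $K_{s0},K_{s1}\subseteq K_s$ with $\varphi^{g_n}>c$. By Lemma 4(b), a sufficiently small $\rho_{n+1}$ preserves these finitely many inequalities for $g_{n+1}$.

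Let $g=\lim_ng_n$ and $K=\bigcap_n\bigcup_{s\in2^n}K_s$. Define $\pi(x)=z$ when $x\in K_{z\restriction n}$ for all $n$. The map $\pi$ is continuous because each level consists of finitely many disjoint compact sets. The sets $K_{z\restriction n}$ shrink to $\pi^{-1}(z)$, so Lemma 2 gives

$$\mathcal H^g_\infty(\pi^{-1}(z))\ge c\qquad(z\in2^{\mathbb N}).\tag{8}$$

Since $g=o(h)$, no fibre is σ-finite for $h$. ∎

**Corollary 8.** *For an analytic set $A$ in a space of diameter at most $1$, the following numbers are equal:*

1. *the minimum of $\mathcal H^h_\infty(A\setminus S)$ over σ-finite sets $S$;*
2. *the supremum of $\mathcal H^g_\infty(A)$ over gauges $g\le h$ with $g=o(h)$;*
3. *the supremum of those $c>0$ for which $A$ contains uncountably many disjoint compact sets with $\mathcal H^h_\infty\ge c$, where $\sup\emptyset=0$.*

*Proof.* The first number is $\varphi^h(A)$. By (8), the other two are at least $\varphi^h(A)$. By (6), the second is at most $\varphi^h(A)$.

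Finally, take a family as in item 3 and a σ-finite set $S$. Only countably many members of the family meet $S$ in positive measure. Any other member shows that $\mathcal H^h_\infty(A\setminus S)\ge c$. ∎

## 6. The complexity of choice

**Proof of Theorem D.** Suppose first that $X$ is not σ-finite. Take $K$ and $\pi$ from Theorem C. For each binary string $s$, with cylinder $[s]$, the set

$$O_s=(X\setminus K)\cup\pi^{-1}([s])$$

is open. Let the oracle enumerate basic balls exhausting $X\setminus K$ and each $O_s$.

A nonempty closed set $P\subseteq2^{\mathbb N}$ is given by a list of cylinders $[s]$ exhausting its complement. The complement of $\pi^{-1}(P)$ is the union of $X\setminus K$ and the corresponding sets $O_s$. We can therefore compute a name for the closed set $\pi^{-1}(P)$. It has positive measure because it contains a fibre.

From a name for any $x\in\pi^{-1}(P)$ we compute $\pi(x)\in P$: for each $n$, search for the unique $s\in2^n$ with $x\in O_s$. This is the required reduction.

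For the converse we use the majority-vote argument of Jockusch and Soare [JS]. Suppose $X$ is σ-finite, and let $\mu$ be a finite Borel measure with the same Borel null sets as $\mathcal H^h$. Choose a Borel map assigning a Cauchy name to each point of $X$. Let $\nu$ be the image of $\mu$ on $\mathbb N^{\mathbb N}$ under this map.

Suppose a reduction exists relative to an oracle $Z$. Enlarge $Z$ so that it computes the $\nu$-measures of cylinders uniformly. Take two disjoint $Z$-computably enumerable sets with no $Z$-computable separating set, and let $P\subseteq2^{\mathbb N}$ be the set of their separating sets. It is nonempty and closed, and it has a $Z$-computable name.

The reduction gives a closed set $F$ with $\mu(F)>0$, and a $Z$-computable functional $\Phi$ that maps every name of every point of $F$ into $P$. Thus the Borel set

$$G=\{p:\Phi(p)\text{ is total and belongs to }P\}$$

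has positive $\nu$-measure. By outer regularity, some cylinder $Q$ satisfies $\nu(G\cap Q)>\frac23\nu(Q)$.

Given $k$, search for a bit $e$ such that

$$\nu\{p\in Q:\Phi(p)(k)=e\}>\tfrac13\nu(Q).$$

The inequality is $Z$-semidecidable and holds for at least one bit. Any set this large meets $G$, so the bit found is the $k$th bit of some separating set. The sequence of bits found is therefore a $Z$-computable separating set, a contradiction. ∎

For compact $X$ we also have $\mathrm C_X\le_{\mathrm W}\mathrm C_{2^{\mathbb N}}$ relative to an oracle [BBP]. In that case, non-σ-finiteness is equivalent to $\mathrm{HC}^h_X\equiv_{\mathrm W}\mathrm C_{2^{\mathbb N}}$ relative to an oracle.

## 7. Sharpness

### Frostman measures can fail to exist for every non-doubling gauge

The next example adapts the Davies–Rogers construction [DR] to a prescribed gauge. Together with Howroyd's theorem, it shows that Problem I has a positive answer for $h$ in all compact metric spaces exactly when $h$ is doubling.

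**Proposition 9.** *For every non-doubling gauge $h$, there is a compact metric space $X$ with $\mathcal H^h(X)>0$ on which every finite Borel measure is carried by an $\mathcal H^h$-null set. In particular, $X$ has no subset of finite positive measure, and no nonzero Borel measure on $X$ satisfies $\mu(C)\le h(|C|)$ for all closed $C$.*

*Proof.* Put $r_0=1$ and $N_0=1$. Choose $r_n>0$ recursively so that

$$h(2r_n)<h(r_{n-1}),\qquad nN_{n-1}h(r_{n-1})\frac{h(r_n)}{h(2r_n)}\le2^{-n}.$$

Let $q_n=\lceil h(2r_n)/h(r_n)\rceil$ and $M_n=\lceil h(r_{n-1})/h(2r_n)\rceil\ge2$.

Let $G_n$ be the graph on the $q_n$-element subsets of $\{1,\dots,3q_n\}$ in which disjoint sets are adjacent. Its chromatic number is $q_n+2$ by Lovász's theorem [Lo]. Let $V_n$ consist of $M_n$ disjoint copies of $G_n$, and put $N_n=N_{n-1}\cdot\#V_n$.

Let $X=\prod_nV_n$. If $x$ and $y$ first differ at coordinate $n$, put

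$$d(x,y)=\begin{cases}r_{n-1}&\text{if }x_n,y_n\text{ lie in different copies},\\2r_n&\text{if }x_n,y_n\text{ are adjacent},\\r_n&\text{otherwise}.\end{cases}$$

These values define a metric on $V_n$ with nonzero distances in $[r_n,r_{n-1}]$. It follows that $d$ is a metric inducing the product topology. Cylinders of length $n$ have diameter $r_n$.

Fix a finite open cover $\mathcal C$ of $X$, and put $w(Y)=\sum_{C\in\mathcal C}h(|C\cap Y|)$. We claim that $w(Q)\ge h(r_n)$ for every cylinder $Q$ of length $n$. For large $n$ this holds because $Q$ lies in a member of $\mathcal C$. Assume it holds for $n$, and let $Q$ have length $n-1$. The copies of $G_n$ divide $Q$ into $M_n$ blocks.

Each block $Y$ has $w(Y)\ge h(2r_n)$. This is immediate if some $|C\cap Y|\ge2r_n$. Otherwise the $n$th coordinates of each $C\cap Y$ form an independent set. Suppose $a$ of the sets $C\cap Y$ meet more than one cylinder of length $n$, and $b$ such cylinders in $Y$ are missed by all these $a$ sets. Then $G_n$ can be coloured with $a+b$ colours. The $a$ sets have diameter $r_n$, so the induction hypothesis gives

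$$w(Y)\ge(a+b)h(r_n)\ge q_nh(r_n)\ge h(2r_n).$$

If some $C$ meets two blocks of $Q$, then $w(Q)\ge h(r_{n-1})$. Otherwise $w(Q)\ge M_nh(2r_n)\ge h(r_{n-1})$. This proves the claim. Compactness and continuity of $h$ now give $\mathcal H^h_\infty(X)\ge h(1)>0$.

Let $\mu$ be a finite Borel measure. Choose $n$ elements of $\{1,\dots,3q_n\}$ independently and uniformly. Let $E_n$ be the set of $x$ whose $n$th coordinate contains one of them. By averaging, some choice gives $\mu(X\setminus E_n)\le(2/3)^n\mu(X)$.

The set $E_n$ is a union of $nN_{n-1}M_n$ sets of diameter at most $r_n$, with total cost at most $2^{1-n}$. Hence $\limsup_nE_n$ is $\mathcal H^h$-null and carries $\mu$. ∎

### The role of continuity

Some authors require only right continuity of gauges. For that class, the existence statements in Theorems B and C have the following exact range.

**Proposition 10.** *Let $h$ be nondecreasing and right-continuous, and vanish exactly at $0$. The following are equivalent.*

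1. *The ratio $h(t)/h(t-)$ is bounded near $0$.*
2. *Every analytic set of positive $\mathcal H^h$-measure contains a compact set of positive measure.*
3. *Every non-σ-finite analytic set contains continuum many disjoint non-σ-finite compact sets.*

*Proof.* Suppose the ratio is at most $\Lambda\ge1$ near $0$. For large $k$, let $t_k=\min\{t:h(t)\ge(2\Lambda)^{-k}\}$. Then $h(t_k)\le\Lambda(2\Lambda)^{-k}$, so $t_k$ decreases strictly to $0$. The piecewise linear gauge taking the value $(2\Lambda)^{-k}$ at $t_k$ is within a factor $2\Lambda$ of $h$ near $0$. Theorems B and C for this gauge give statements 2 and 3.

Now suppose statement 1 fails, and take $\mathbb N=\{1,2,\dots\}$. We can choose $r_s>0$, for $s\in\mathbb N^{<\mathbb N}$, with

$$r_{sk}<r_s/2,\qquad\sum_kh(r_{sk})=\infty\ \text{ for every }s,\qquad\sum_sh(r_s-)<\infty.$$

To choose the values at the children of $s$, take $t_j<r_s/2$ with $h(t_j)\le1$ and with $\sum_jh(t_j-)/h(t_j)$ as small as desired. Then use each $t_j$ exactly $\lceil1/h(t_j)\rceil$ times.

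On $X=\mathbb N^{\mathbb N}$, put

$$d(x,y)=r_s\Big(1-\frac1{\max(k,l)}\Big)\qquad\text{if }x\in[sk],\ y\in[sl],\ k\ne l.$$

This is a complete ultrametric inducing the usual topology. A subset of $[s]$ has diameter less than $r_s$ exactly when it meets only finitely many of the cylinders $[sk]$. Every compact $K$ is therefore null, because

$$\mathcal H^h_\infty(K)\le\sum_{s\in\mathbb N^n}h(r_s-)\longrightarrow0.$$

Suppose that $X$ has a cover $(C_i)$ of cost less than $h(r_\emptyset)$. Call $s$ *good* if every $C_i$ meeting $[s]$ lies inside $[s]$ and has diameter less than $r_s$. The empty string is good.

Let $s$ be good. A set $C_i$ that meets two children of $s$ has diameter at least $r_s/2$. So there are only finitely many such sets, and each meets only finitely many children. Among the remaining children, each one that is not good contains its own $C_i$ with $|C_i|\ge r_{sk}$. Since $\sum_kh(r_{sk})=\infty$, infinitely many children are good.

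There are therefore uncountably many branches consisting of good strings. A set $C_i$ containing such a branch must be a singleton, which is a contradiction. Hence $\mathcal H^h(X)>0$, and statement 2 fails.

Finite Borel measures on $X$ are inner regular with respect to compact sets. Since all compact sets are null, $X$ cannot be σ-finite. So statement 3 fails as well. ∎
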